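\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cl}[Thm]{Claim}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Emp}[Thm]{}
\newtheorem{Conv}{}[section]
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\lcm}{\operatorname{lcm}}

\begin{document}

\title[Multipliers of postcritically finite endomorphisms]
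{Multipliers of postcritically finite endomorphisms and a non-archimedean
Fatou theorem in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend to every dimension the theorem of Benedetto, Ingram, Jones and Levy
that a sufficiently attracting, but not superattracting, cycle over a
non-archimedean field forces the postcritical set to be infinite. It follows
that if $\la$ is a nonzero multiplier at a point of period $m$ of a
postcritically finite endomorphism of $\PP^N$ of degree $d$ in characteristic
zero, then $c^m/\la$ is an algebraic integer, for an explicit integer
$c=c(d,N)$. This bounds the height of $\la$ independently of the map. In
characteristic $p>d^N$, all multipliers are algebraic over $\mathbb F_p$.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

Let $f$ be an endomorphism of $\PP^N$ of degree $d\geq 2$ over an algebraically
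closed field, and let $z$ be a point of period $m$. The eigenvalues of the
differential of $f^m$ at $z$ are called the {\em multipliers} of $z$. The
{\em postcritical set} $P(f)$ is the union of the forward images of the critical
hypersurface, and $f$ is {\em postcritically finite}, or PCF, if this union is
algebraic.

When $N=1$ and the field is $\mathbb C$, a theorem of Fatou says that a cycle
with multiplier $0<|\la|<1$ attracts an infinite critical orbit. A PCF map
therefore has no such cycle. Over a $p$-adic field this is false, as the fixed
point $1$ of $x\mapsto x^p$ shows. Benedetto, Ingram, Jones and Levy \cite{BIJL}
discovered that the theorem survives if the multiplier is small enough: for a
fixed point it suffices that $0<|\la|<\min_{1\leq j\leq d}|j|^d$. They deduced
that the fixed point multipliers of PCF maps of degree $d$ have bounded height.
Rivera-Letelier \cite{RL} found the sharp threshold below which a cycle attracts
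some critical point, with finite or infinite orbit.

For $N>1$ the complex problem has recently been settled. After partial results
of Astorg \cite{As}, Le, and Sun and Zhao \cite{SZ}, Le \cite{Le} proved that
every nonzero multiplier of a complex PCF endomorphism of $\PP^N$ has modulus
greater than one, and hence is algebraic. This leaves open what happens at the
finite places. Which primes can divide a multiplier, and to what power? Is the
height of a multiplier bounded in terms of $d$, $N$ and $m$? Height bounds are
known in special families by the work of Ingram \cite{In}, and on a dense open
subset of the moduli space by the work of Gauthier, Taflin and Vigny \cite{GTV}.
The latter paper also shows that the PCF maps lie in a proper subvariety, so a
bound on an open subset need not apply to any of them.

We answer these questions by proving the theorem of \cite{BIJL} in every
dimension. Put $D:=d^N$ and $\ell_D:=\lcm(1,\dots,D)$, and work over a complete
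non-archimedean field of characteristic zero or greater than $D$. Our main
result, Theorem \ref{T:main}, says that if a point $z$ of period $m$ has a
multiplier with
\[
0<|\la|<|\ell_D|^{Dm},
\]
then no analytic hypersurface near $z$ contains the germ of $P(f)$. Under the
weaker condition $|\la|<|\ell_D|^m$, the point $z$ lies in the closure of $P(f)$.
Nothing is assumed about the other multipliers of $z$, and $\PP^N$ can be
replaced by any smooth projective variety with a polarized endomorphism.

For a PCF map in characteristic zero it follows that $\ell_D^{Dm}/\la$ is an
algebraic integer. Thus only primes $p\leq d^N$ can divide a nonzero multiplier.
Together with Le's theorem this gives $h(\la)\leq mD\log\ell_D$ for all PCF
endomorphisms of $\PP^N$. In characteristic $p>d^N$ we find that all multipliers
of a PCF map lie in $\ov{\mathbb F}_p$. We do not claim that the constants are
optimal when $N>1$, and our height bounds concern the multipliers and not the
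maps.

As in the complex theory, we study inverse branches. We choose a small analytic
disc through $z$ tangent to an eigenvector, and pull it back $mn$ times along
the cycle. The derivative of the pullback at the center is multiplied by
$\la^{-n}$. On the other hand, each step shrinks the radius of convergence by at
most a fixed factor. A Schwarz lemma then bounds $|\la|$ from below.

Two difficulties have to be overcome. First, if some multiplier of $z$ is zero,
then there are no inverse branches at $z$. They exist only on a certain formal
invariant germ, and we have to show that this germ converges. For complex PCF
maps the existence of a convergent germ is part of \cite[Thm. 3.3.1]{SZ}. We give
a local algebraic proof, which plays the adic contraction of the ideal of the
germ against the lifting of vector fields. Secondly, $z$ may lie on $P(f)$, and
even in its singular locus. The coverings of the disc are then branched at the
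center and may be wild. We control them by the slope of the different, a method
that goes back to L\"utkebohmert \cite{Lu} and Ramero \cite{Ra}, in the form
given to it by Cohen, Temkin and Trushin \cite{CTT}.

Here is the plan. Section \ref{S:basic} sets up the objects we work with and
states three propositions about them. Section \ref{S:main} derives the main
theorem from these propositions, and then the consequences for PCF maps. The
propositions are proved in Sections \ref{S:restr}, \ref{S:conv} and
\ref{S:disc}. They concern the restriction of a branched covering to a
subvariety of its branch locus, the convergence of the invariant germ, and
coverings of a disc.

\section*{Notation and conventions}

\begin{Conv}
The letter $K$ denotes an algebraically closed field, complete with respect to a
nontrivial non-archimedean absolute value. Analytic spaces are rigid analytic
spaces over $K$, and closures are taken in the topology of $K$-points defined by
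the absolute value. Tate algebras and rings of convergent power series over $K$
are regular and excellent (see \cite[\S1.1]{Co}), and the latter are henselian.
\end{Conv}

\begin{Conv}
Radii denoted by $r$ or $s$ belong to $|K^\times|$. We write $\Delta(r)$ for the
closed disc $|t|\leq r$, $S_r$ for its ring of analytic functions, and
$M_r:=\Frac S_r$. The ring $S_r$ is a principal ideal domain, and its units have
constant absolute value. By expansion at $0$, we regard all the $M_r$ as
subfields of $K((t))$.
\end{Conv}

\begin{Conv}
We put $\ell_D:=\lcm(1,\dots,D)$. This integer is nonzero in a field if and only
if the characteristic is zero or greater than $D$. In $K$ we have
$|\ell_D|=\min_{1\leq j\leq D}|j|$. The absolute logarithmic Weil height of an
algebraic number $\la$ is written $h(\la)$.
\end{Conv}

\begin{Conv}
We call a finite extension of fields {\em tame} if it is separable and the
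degree of its Galois closure is not divisible by the characteristic. If $R$ is a
normal Noetherian domain, a finite extension of $\Frac R$ is {\em unramified
over $R$} if the integral closure of $R$ in it is finite \'etale over $R$. Both
properties pass to subextensions and to Galois closures. The residue field of a
prime $\fq$ is written $\kappa(\fq)$.
\end{Conv}

\section{Basic constructions} \label{S:basic}

\subsection{Postcritical sets}

\begin{Emp} \label{E:setup}
{\bf Polarized endomorphisms.}
Let $X$ be a smooth connected projective variety of dimension $N\geq1$ over an
algebraically closed field $k$. Let $f:X\to X$ be a morphism such that
$f^*\mathcal L\cong\mathcal L^{\otimes d}$ for an ample line bundle $\mathcal L$
and an integer $d\geq2$. Then $f$ is finite and flat of degree $D:=d^N$.
{\em We always assume that $\ell_D\neq0$ in $k$.} In particular, $f$ is
separable.

The locus $\Crit(f)$ where $f$ is not \'etale is a hypersurface or is empty. Put
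\[
P(f):=\bigcup_{j\geq1}f^j(\Crit(f))\subset X(k).
\]
This set contains the critical values of all iterates of $f$.
\end{Emp}

\begin{Def} \label{D:thin}
(a) We call $f$ {\em postcritically finite} (PCF) if $P(f)$ is not Zariski dense.
In this case $P(f)$ is a finite union of hypersurfaces, and $f$ remains PCF over
every algebraically closed extension of $k$.

(b) Let $k=K$ and $z\in X(K)$. We say that $P(f)$ is {\em thin at $z$} if there
are a closed polydisc neighborhood $B$ of $z$ and a nonzero analytic function
$h$ on $B$ that vanishes on $P(f)\cap B$.
\end{Def}

If $f$ is PCF, then $P(f)$ is thin at every point.

\begin{Def}
Let $T$ be a regular domain containing $K$, and let $0\neq h\in T$. A finite flat
$T$-algebra is {\em $h$-admissible} if it is \'etale over $T[1/h]$ and its residue
fields at minimal primes are tame extensions of $\Frac T$.
\end{Def}

\begin{Emp} \label{E:adm}
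{\bf Examples.} In the situation of Definition \ref{D:thin} (b), let $T$ be the
ring of analytic functions on $B$, and let $\OO\supset T$ be the ring of analytic
germs at $z$.

(a) For $j\geq0$ define $T_j$ by $\Spec T_j=\Spec T\times_{X,f^j}X$. This algebra
is $h$-admissible. Indeed, $h$ vanishes at every closed point of its branch
locus, hence on the whole branch locus, because $T$ is a Jacobson ring. Moreover,
the extension of function fields defined by $f^j$ is a tower of separable
extensions of degree $D$. The degree of its Galois closure therefore divides a
power of $D!$, and this remains true after base change.

(b) If $f^j(z)=z$, then $(f^j)^*:\OO\to\OO$ is a direct factor of the
$\OO$-algebra $\OO\otimes_TT_j$. So it is $h$-admissible as well.
\end{Emp}

\subsection{Restriction of coverings}

The next proposition says that a family of coverings with a common branch locus
still has a common branch locus over any irreducible subvariety, even one on
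which $h$ vanishes. It is proved in Section \ref{S:restr}. Restrictions of
complex PCF maps to invariant subvarieties were studied from this point of view
in \cite{As}.

\begin{Prop} \label{P:restr}
Let $T$ be an excellent regular domain containing $K$, let $0\neq h\in T$, and
let $R=T/\fq$ for a prime $\fq$. There exists $0\neq g\in R$ such that $R[1/g]$ is
regular and the following holds. For every $h$-admissible $T$-algebra $T'$ and
every prime $\fq'$ of $T'$ over $\fq$, the extension $\kappa(\fq')/\kappa(\fq)$
is tame and unramified over $R[1/g]$.
\end{Prop}

\subsection{The invariant germ}

\begin{Emp} \label{E:germ}
{\bf The contracted ideal.}
Let $k=K$ and $f^m(z)=z$. Let $(\OO,\fm)$ be the ring of analytic germs at $z$,
and write $\sigma:=(f^m)^*$ for the induced endomorphism of $\OO$ and of its
completion $\wh\OO$. Put
\[
\fp:=\{a\in\wh\OO\ :\ \sigma^n(a)\to0\text{ in the $\fm$-adic topology}\}.
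\]
This is an ideal, and $\sigma^{-1}(\fp)=\fp$. Let $w$ be the number of nonzero
multipliers of $z$, counted with multiplicity.
\end{Emp}

\begin{Lem} \label{L:fitting}
The quotient $\wh\OO/\fp$ is a ring of formal power series in $w$ variables, and
$\sigma$ acts on it as an automorphism. The eigenvalues of $\sigma$ on its
cotangent space are the nonzero multipliers of $z$.
\end{Lem}

\begin{proof}
Each finite-dimensional algebra $\OO/\fm^j$ is the direct sum of the image and
the kernel of a high power of $\sigma$. The image is a subalgebra on which
$\sigma$ is bijective, and the kernel is an ideal. The transition maps respect
these decompositions, so they are surjective on each summand. In the limit we get
$\wh\OO=Q\oplus\fp$, where $Q$ is a closed subalgebra on which $\sigma$ is
bijective.

Choose $y_1,\dots,y_w\in Q$ and $y_{w+1},\dots,y_N\in\fp$ lifting a basis of
$\fm/\fm^2$. Then $K[[y_1,\dots,y_w]]\subset Q$ and
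$(y_{w+1},\dots,y_N)\subset\fp$. These two subspaces already span $\wh\OO$, so
both inclusions are equalities.
\end{proof}

In general $\fp$ defines only a formal subvariety of $X$. The following result,
proved in Section \ref{S:conv}, shows that it converges in the case that
interests us.

\begin{Prop} \label{P:conv}
Suppose that $P(f)$ is thin at $z$. Then $\fp$ is generated by $\fp\cap\OO$.
Consequently, $\fp\cap\OO$ defines a smooth analytic germ $W\subset X$ at $z$,
the map $f^m$ restricts to an automorphism of this germ, and its eigenvalues on
$T_zW$ are the nonzero multipliers of $z$.
\end{Prop}

\subsection{Coverings of a disc}

Over $\mathbb C$, a local section at $0$ of a covering of a disc that is branched
only over $0$ extends to the whole disc. Over $K$ it extends to a smaller disc,
whose size is given by the following proposition. The proof occupies Section
\ref{S:disc}.

\begin{Prop} \label{P:disc}
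Let $D\geq1$ be an integer such that $\ell_D\neq0$ in $K$.

(a) Let $E\subset K((t))$ be an extension of $M_r$ of degree at most $D$ that is
unramified over $S_r[1/t]$. Then $E\subset M_s$ for every $s<|\ell_D|^Dr$.

(b) Let $Y_n\to\dots\to Y_1\to Y_0=\Delta(r)$ be finite \'etale maps, each of
degree at most $D$. Then every germ at $0$ of a section of $Y_n\to Y_0$ extends
to $\Delta(s)$ for every $s<|\ell_D|^{n+1}r$.
\end{Prop}

\subsection{A Schwarz lemma}

\begin{Emp} \label{E:emb}
Let $k=K$ and $z\in X(K)$. Embed $X$ in $\PP^M$ by a power of $\mathcal L$ so high
that $f$ is given on $X$ by a tuple $F=(F_0,\dots,F_M)$ of forms of degree $d$
with no common zero on $X$. Choose coordinates with $z=[1:0:\dots:0]$. Let
$x_1,\dots,x_M$ be the corresponding affine coordinates, and let $U\subset X$ be
the neighborhood of $z$ on which $|x_i|\leq1$ for all $i$. We use the maximum norm
on $K^{M+1}$ and on $T_zX\subset K^M$.
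\end{Emp}

The following lemma is a non-archimedean form of the normality of inverse
branches (compare \cite{Ue}).

\begin{Lem} \label{L:schwarz}
There is a constant $C$ with the following property. If $\varphi:\Delta(s)\to X$
is analytic, $\varphi(0)=z$, and $f^j(\varphi(\Delta(s)))\subset U$ for some
$j\geq0$, then $\|\varphi'(0)\|\leq C/s$.
\end{Lem}

\begin{proof}
By the Nullstellensatz, $\log\|F(v)\|-d\log\|v\|$ is bounded on the set of nonzero
$K$-points $v$ of the cone over $X$. Summing a geometric series, we find $c$ such
that
\begin{equation} \label{Eq:green}
\big|\,d^{-j}\log\|F^j(v)\|-\log\|v\|\,\big|\leq c
\end{equation}
for all such $v$ and all $j$.

Write $\varphi=[\Phi_0:\dots:\Phi_M]$, where the $\Phi_i\in S_s$ have no common
zero and $\Phi(0)=(1,0,\dots,0)$. Let $u$ be the first coordinate of $F^j(\Phi)$.
Since $f^j\circ\varphi$ takes values in $U$, we have $\|F^j(\Phi(t))\|=|u(t)|$
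for all $t$. Hence $u$ is a unit, and $\|F^j(\Phi(t))\|$ does not depend on $t$.
By \eqref{Eq:green}, $\|\Phi(t)\|\leq e^{2c}$ on $\Delta(s)$. As
$\varphi'(0)=(\Phi_1'(0),\dots,\Phi_M'(0))$, the Cauchy inequality gives the
assertion with $C=e^{2c}$.
\end{proof}

\section{Main results} \label{S:main}

\subsection{Small multipliers and the postcritical set}

\begin{Thm} \label{T:main}
Let $f:X\to X$ be a polarized endomorphism of degree $D$ over $K$, as in
\ref{E:setup}. Let $z\in X(K)$ satisfy $f^m(z)=z$, and let $\la$ be a nonzero
eigenvalue of the differential of $f^m$ at $z$.

(a) If $P(f)$ is thin at $z$, then $|\la|\geq|\ell_D|^{Dm}$.

(b) If $z$ is not in the closure of $P(f)$, then $|\la|\geq|\ell_D|^m$.

\noindent In particular, if the residue characteristic of $K$ is zero or greater
than $D$, then $|\la|\geq1$ in both cases.
\end{Thm}

\begin{Rem}
(a) For $X=\PP^1$, thinness at $z$ means that $z$ is not an accumulation point of
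$P(f)$. So for $m=1$, part (a) is the theorem of \cite{BIJL} quoted in the
introduction, with the same constant. For $X=\PP^1$, part (b) is the bound of
\cite{RL}.

(b) If $d$ is a power of $p$, the fixed point $1$ of $x\mapsto x^d$ over
$\mathbb C_p$ gives equality in part (b).

(c) Some restriction on the characteristic is needed. In characteristic $p$ the
only critical point of $x\mapsto x^p+\la x$, $\la\neq0$, is the fixed point
$\infty$, while the multiplier at $0$ is arbitrary.
\end{Rem}

\begin{proof}[Proof of the theorem]
We use the notation of \ref{E:emb}, and begin with the easier assertion.

(b) Choose an eigenvector $\xi\in T_zX$ for $\la$ and an analytic map
$\gamma:\Delta(r)\to U$ with $\gamma(0)=z$ and $\gamma'(0)=\xi$, whose image does
not meet $P(f)$. The spaces $Y_j:=\Delta(r)\times_{X,f^j}X$ form a tower of finite
\'etale maps of degree $D$. By Proposition \ref{P:disc} (b), the local section of
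$Y_{mn}$ through $(0,z)$ extends to $\Delta(s)$ for every $s<|\ell_D|^{mn+1}r$. It
gives a map $\varphi:\Delta(s)\to X$ with $\varphi(0)=z$ and
$f^{mn}\circ\varphi=\gamma$. Since $f^m$ is \'etale at $z$, we have
$\varphi'(0)=\la^{-n}\xi$. Lemma \ref{L:schwarz} now yields
\[
|\la|^{-n}\|\xi\|\leq Cr^{-1}|\ell_D|^{-mn-1}.
\]
It remains to take $n$-th roots and let $n\to\infty$.

(a) Put $\ep:=|\ell_D|^D$. Choose $B$ and $h$ as in Definition \ref{D:thin} (b),
with $B\subset U$, and let $T$ and $T_j$ be as in \ref{E:adm}. Let $W$ be the germ
of Proposition \ref{P:conv}, let $A:=\OO/(\fp\cap\OO)$ be its local ring, and let
$R\subset A$ be the image of $T$. Choose $g\in R$ by Proposition \ref{P:restr}.

For $j\geq0$ define a germ of an analytic map $\psi_j:W\to X$ by
\[
\psi_j:=f^{mn-j}\circ(f^m|_W)^{-n},\qquad mn\geq j.
\]
It does not depend on $n$. The map $\psi_0$ is the inclusion, and
$f\circ\psi_{j+1}=\psi_j$. Since $f^j\circ\psi_j=\psi_0$, the map $\psi_j$ defines
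a homomorphism of $T$-algebras $T_j\to A$. Let $R_j$ be the normalization of its
image. As $A$ is regular, $R_j\subset A$. By the choice of $g$, the algebra
$R_j[1/g]$ is finite \'etale over $R[1/g]$.

Choose an eigenvector $\xi\in T_zW$ for $\la$. There is a germ of an analytic arc
$\gamma$ in $W$ with $\gamma(0)=z$, $\gamma'(0)=\xi$ and $g\circ\gamma\neq0$.
Indeed, in coordinates on $W$ we can take $\gamma(t)=t\xi+t^2\eta$ for a suitable
$\eta$: for a fixed small $t\neq0$, these points fill an open set as $\eta$ runs
through the unit polydisc. Fix $r$ so small that $\gamma$ maps $\Delta(r)$ to $B$
and $g\circ\gamma$ has no zero in $\Delta(r)\smallsetminus\{0\}$.

Put $\gamma_j:=\psi_j\circ\gamma$, and regard it as a point of $X(K((t)))$. For
$s\leq r$, let $M_s(\gamma_j)\subset K((t))$ be the field generated over $M_s$ by
its coordinates.

\begin{Cl} \label{C:arc}
(i) For all $j\geq0$ and $s\leq r$, the field $M_s(\gamma_j)$ is a finite
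extension of $M_s$, unramified over $S_s[1/t]$.

(ii) If $s<\ep^jr$, then $\gamma_j\in X(M_s)$.
\end{Cl}

To prove (i), note that pullback by $\gamma$ maps $R[1/g]$ to $S_s[1/t]$ and
$R_j[1/g]$ to $K((t))$. So we get a homomorphism
\[
S_s[1/t]\otimes_{R[1/g]}R_j[1/g]\longrightarrow K((t)).
\]
Its source is finite \'etale over $S_s[1/t]$, hence is a product of normal domains.
Its kernel is a prime lying over $0$, so its image is one of these factors. The
point $\gamma_j$ is defined over this image, because $\psi_j$ factors through
$\Spec R_j\to\Spec T_j\to X$. This gives (i).

We prove (ii) by induction on $j$, the case $j=0$ being clear. Given
$s<\ep^{j+1}r$, choose $s'$ with $s/\ep<s'<\ep^jr$. By induction,
$\gamma_j\in X(M_{s'})$. The point $\gamma_{j+1}$ lies in the fiber of $f$ over
$\gamma_j$, so $M_{s'}(\gamma_{j+1})$ has degree at most $D$ over $M_{s'}$. By (i)
and Proposition \ref{P:disc} (a), this field is contained in $M_s$. The claim is
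proved.

Since $X$ is projective and $S_s$ is a principal ideal domain, $X(M_s)=X(S_s)$.
Thus for every $s<\ep^{mn}r$ the germ $\gamma_{mn}$ extends to an analytic map
$\Delta(s)\to X$. It satisfies $\gamma_{mn}(0)=z$,
$\gamma_{mn}'(0)=\la^{-n}\xi$ and $f^{mn}\circ\gamma_{mn}=\gamma$. By Lemma
\ref{L:schwarz},
\[
|\la|^{-n}\|\xi\|\leq Cr^{-1}\ep^{-mn}
\]
for all $n$. Hence $|\la|\geq\ep^m$.
\end{proof}

\subsection{Multipliers of postcritically finite maps}

The constants in Theorem \ref{T:main} do not depend on $f$ or on $P(f)$. We can
therefore apply it to all absolute values at once.

\begin{Thm} \label{T:pcf}
Let $f:X\to X$ be a PCF polarized endomorphism of degree $D$ over an algebraically
closed field $k$, as in \ref{E:setup}. Let $\la$ be a nonzero multiplier of a
point $z$ of period $m$.

(a) If $k$ has characteristic zero, then $\ell_D^{Dm}/\la$ is an algebraic
integer. If moreover $z\notin P(f)$, then $\ell_D^m/\la$ is an algebraic integer.

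(b) If $k$ has characteristic $p>D$, then $\la$ is algebraic over $\mathbb F_p$.
\end{Thm}

\begin{proof}
Put $\alpha:=\ell_D^{Dm}/\la$ if $z\in P(f)$, and $\alpha:=\ell_D^m/\la$ otherwise.
For both assertions it suffices to show that $\alpha$ is integral over the image
of $\mathbb Z$ in $k$.

Suppose not. Then $\alpha$ is either transcendental over the prime field or a
non-integral algebraic number. In both cases the field generated by $\alpha$ has a
non-archimedean absolute value with $|\alpha|>1$. Extend it to $k$, and let $K$ be
the completion, which is algebraically closed. Over $K$ the postcritical set is a
proper Zariski closed subset. So it is thin at $z$, and if $z\notin P(f)$ then $z$
is not in its closure. Theorem \ref{T:main} gives $|\alpha|\leq1$, a
contradiction.
\end{proof}

\begin{Cor} \label{C:height}
Let $f$ be a PCF endomorphism of $\PP^N$ of degree $d\geq2$ in characteristic
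zero, put $D=d^N$, and let $\la$ be a nonzero multiplier of a point $z$ of period
$m$.

(a) We have $h(\la)\leq mD\log\ell_D$. If $z\notin P(f)$, then
$h(\la)\leq m\log\ell_D$.

(b) For given $N$, $d$, $m$ and $e$, only finitely many numbers of degree at most
$e$ over $\mathbb Q$ occur as $\la$, as $f$ and $z$ vary.

(c) Suppose that $f$ is defined over a number field. Let $S$ consist of the
archimedean places, the places of bad reduction of $f$, and the places above the
primes $p\leq D$. Then all nonzero multipliers of all cycles of $f$ are units at
every place that does not lie above $S$.
\end{Cor}

\begin{proof}
(a) We use the Main Theorem of \cite{Le}: every multiplier of a PCF endomorphism
of $\PP^N_{\mathbb C}$ of degree at least $2$ is zero or has modulus greater than
one. The triple $(f,z,\la)$ is defined over a finitely generated field, to which
every embedding of $\mathbb Q(\la)$ in $\mathbb C$ extends. So all conjugates of
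$1/\la$ lie in the unit disc, and the archimedean places contribute nothing to
$h(1/\la)=h(\la)$. If $c$ is a positive integer such that $c/\la$ is integral, the
finite places contribute at most $\log c$. Now apply Theorem \ref{T:pcf} (a).

(b) This follows from (a) and Northcott's theorem.

(c) Let $v$ be a place not above $S$. Theorem \ref{T:pcf} (a) gives
$|\la|_v\geq1$. By good reduction the differential of $f^m$ at $z$ preserves a
lattice, so $|\la|_v\leq1$.
\end{proof}

\begin{Rem}
Le's theorem enters only in parts (a) and (b) of the corollary. In particular,
Theorem \ref{T:pcf} (a) gives a proof of the algebraicity of multipliers
\cite[Cor. 8.1]{Le} that uses no complex analysis.
\end{Rem}

\section{Branching over a subvariety} \label{S:restr}

This section proves Proposition \ref{P:restr}. If $\fq=0$ we can take $g=h$, so
we assume that $\fq\neq0$. We are free to replace $T$ by $T[1/a]$ for a fixed
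$a\notin\fq$, provided that we multiply $g$ by the image of $a$.

\subsection{Passage to the exceptional divisor}

\begin{Emp} \label{E:blow}
{\bf Choice of $g$.}
Since $T$ is excellent, we may assume that $R$ is regular and that $\fq$ is
generated by a regular sequence $y_1,\dots,y_c$. Consider the chart
$\widetilde T:=T[y_2/y_1,\dots,y_c/y_1]$ of the blow-up of $\fq$. It is a regular
domain, and $\widetilde T/y_1\widetilde T$ is a polynomial ring
$R[u]=R[u_2,\dots,u_c]$.

Write $h=y_1^bh_1$, where $h_1\in\widetilde T$ has nonzero image $\ov h_1\in R[u]$.
Let $g$ be a nonzero coefficient of $\ov h_1$. Inverting a lift of $g$ to $T$, we
may assume that $g$ is a unit. Put
\[
Z:=\Spec\widetilde T[1/h_1],\qquad H:=\{y_1=0\}=\Spec R[u,1/\ov h_1]\subset Z.
\]
Then $H$ is a regular divisor in the regular scheme $Z$, the map $H\to\Spec R$ is
smooth and surjective, and $Z\smallsetminus H$ maps to $\Spec T[1/h]$.
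\end{Emp}

\subsection{Descent from the exceptional divisor}

\begin{Emp}
{\bf Proof of Proposition \ref{P:restr}.}
Let $T'$ and $\fq'$ be given, and choose a minimal prime of $T'$ contained in
$\fq'$. Let $L$ be the Galois closure of its residue field over $\Frac T$, let $G$
be the Galois group, and let $T_L$ be the integral closure of $T$ in $L$. Then
$T_L$ is \'etale over $T[1/h]$, and $|G|$ is invertible in $T$. The field
$\kappa(\fq')$ embeds over $\kappa(\fq)$ in the residue field of some prime of
$T_L$ over $\fq$, and $G$ permutes these primes transitively. So it suffices to
find one prime $\fq''$ of $T_L$ over $\fq$ whose residue field is tame and
unramified over $R$.

Let $Z_L$ be the normalization of $Z$ in $L$. It is \'etale over
$Z\smallsetminus H$ and tamely ramified along $H$. By Abhyankar's lemma
\cite[XIII, \S5]{SGA1}, \'etale locally on $Z$ it is a disjoint union of coverings
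obtained by extracting a root of $y_1$. Hence the reduced preimage of $H$ in $Z_L$
is finite \'etale over $H$. Let $L_0$ be the function field of one of its
components, and let $\fq''$ be the image in $\Spec T_L$ of the generic point of
this component. Then
\[
\kappa(\fq)(u)\subset\kappa(\fq'')(u)\subset L_0,
\]
and $L_0$ is unramified over $H$.

It follows that $\kappa(\fq'')$ is separable over $\kappa(\fq)$. It is then Galois,
with group a subquotient of $G$, so it is tame. Let $R''$ be the integral closure
of $R$ in $\kappa(\fq'')$. The normalization of $H$ in $\kappa(\fq'')(u)$ is
$\Spec R''[u,1/\ov h_1]$, and it is \'etale over $H$. Since $H\to\Spec R$ is
faithfully flat, $R''$ is \'etale over $R$. \qed
\end{Emp}

\section{Convergence of the invariant germ} \label{S:conv}

This section proves Proposition \ref{P:conv}. We consider the smallest analytic
germ containing the formal subvariety defined by $\fp$, and show that enough of
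its vector fields are tangent to that subvariety.

\subsection{Lifting of vector fields}

\begin{Lem} \label{L:der}
Let $C_0\subset C_1$ be a finite extension of normal Noetherian domains containing
$K$, and let $0\neq g\in C_0$. Suppose that the extension of fraction fields is
tame and unramified over $C_0[1/g]$. Then for every $K$-derivation $\theta$ of
$C_0$, the derivation $g\theta$ extends to $C_1$.
\end{Lem}

\begin{proof}
By separability, $g\theta$ extends uniquely to $\Frac C_1$. As $C_1$ is normal, it
is enough to show that the extension preserves the localization of $C_1$ at each
prime of height one. Such a prime lies over a prime of height one of $C_0$.
Derivations extend uniquely along \'etale maps, so we may pass to the strict
henselizations $V_0\subset V_1$ of the two discrete valuation rings.

By tameness, $V_1=V_0[\varpi]$, where $\pi:=\varpi^e$ is a uniformizer of $V_0$ and
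$e$ is invertible. If $g$ is a unit of $V_0$, then $e=1$ and there is nothing to
prove. Otherwise $\pi$ divides $g$, and
$g\theta(\varpi)=\varpi\,\theta(\pi)\,g/(e\pi)$ belongs to $V_1$.
\end{proof}

\subsection{Tangency to the formal germ}

\begin{Emp} \label{E:A}
{\bf The analytic closure.}
We keep the notation of \ref{E:germ}, and put $\fq:=\fp\cap\OO$, $A:=\OO/\fq$ and
$e:=\dim A$. By Lemma \ref{L:fitting}, $\fq$ is prime. Since
$\sigma^{-1}(\fq)=\fq$, the map $\sigma$ induces a finite injective endomorphism
of $A$, and hence of its normalization $A^\nu$.

The ring $A$ is excellent and henselian. So $A^\nu$ is local and finite over $A$,
and its completion $\wh{A^\nu}$ is a normal local domain. In particular, the
subring $\wh A=\wh\OO/\fq\wh\OO$ is a domain. Let $\ov\fp$ be the image of $\fp$ in
$\wh A$. We have to show that $\ov\fp=0$. As $\dim\wh A=e$ and
$\dim\wh A/\ov\fp=w$, it suffices to prove that $e\leq w$.

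Apply Proposition \ref{P:restr} to $\OO$, $h$ and $\fq$, and to the algebras
$\sigma^n:\OO\to\OO$ of \ref{E:adm} (b). We obtain $0\neq g\in A$ such that Lemma
\ref{L:der} applies to $\sigma^n:A^\nu\to A^\nu$ for every $n$, with this same
$g$.
\end{Emp}

\begin{Cl} \label{C:tangent}
Let $\theta$ be a $K$-derivation of $A^\nu$ that preserves $A$. Then the continuous
extension of $g\theta$ to $\wh A$ preserves $\ov\fp$.
\end{Cl}

\begin{proof}
By Lemma \ref{L:der}, for every $n$ there is a derivation $\theta_n$ of $A^\nu$
with
\[
\theta_n\circ\sigma^n=\sigma^n\circ(g\theta).
\]
By the Leibniz rule, $\theta_n(\fm^jA^\nu)\subset\fm^{j-1}A^\nu$ for all $j$ and
$n$. Both the identity and these inclusions pass to the completion.

Let $a\in\ov\fp$. Then $\sigma^n(a)\to0$. Since the inclusions above are uniform in
$n$, the elements $\sigma^n(g\theta(a))=\theta_n(\sigma^n(a))$ tend to $0$ in
$\wh{A^\nu}$. By the Artin--Rees lemma they tend to $0$ in $\wh A$, and hence in
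$\wh A/\ov\fp$. But $\sigma$ is an automorphism of this last ring, so it preserves
the order of every element. Therefore $g\theta(a)\in\ov\fp$.
\end{proof}

\begin{Emp}
{\bf Proof of Proposition \ref{P:conv}.}
Let $v_1,\dots,v_N$ be analytic coordinates at $z$. The ideal $\fq\OO_\fq$ is
generated by $N-e$ elements. Hence the gradients of the elements of $\fq$ span a
subspace of $(\Frac A)^N$ of dimension at most $N-e$. Clearing denominators in
vectors orthogonal to this subspace, we obtain $K$-derivations
$\theta_1,\dots,\theta_e$ of $A$ such that the matrix $(\theta_i(v_j))$ has rank
$e$. Since $A^\nu$ is finite over $A$, after multiplying the $\theta_i$ by a nonzero
element of $A$ we may assume that they preserve $A^\nu$.

By Claim \ref{C:tangent}, the $g\theta_i$ induce continuous $K$-derivations of
$\wh A/\ov\fp\cong K[[y_1,\dots,y_w]]$. The matrix $(g\theta_i(v_j))$ has a nonzero
minor of size $e$ in $A$, and $A$ embeds in $\wh A/\ov\fp$ by the definition of
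$\fq$. So the induced derivations are linearly independent. The module of
continuous $K$-derivations of $K[[y_1,\dots,y_w]]$ has rank $w$, whence $e\leq w$.

Thus $\fp=\fq\wh\OO$. By Lemma \ref{L:fitting}, $\wh A$ is regular and $\sigma$ is
an automorphism of it with the stated eigenvalues. So $A$ is the local ring of a
smooth germ $W$, and $f^m|_W$ is invertible by the inverse function theorem. \qed
\end{Emp}

\section{Radii of convergence} \label{S:disc}

This section proves Proposition \ref{P:disc}. Estimates of this kind go back to
Dwork and Robba \cite{DR} and to L\"utkebohmert \cite{Lu}. We need explicit
constants, for coverings branched over the center and for towers, so we give the
proofs.

\subsection{Coverings branched over the center}

\begin{Emp} \label{E:diff}
{\bf The different function.}
Let $\pi:Y\to\Delta(r)$ be a finite generically \'etale map from a smooth connected
affinoid curve, and view both as Berkovich spaces. Fix $s<r$. For real
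$\rho\in[s,r]$, let $\zeta_\rho$ be the point defined by the supremum norm on
$|t|\leq\rho$. For $y$ over $\zeta_\rho$, let $n_y$ and $\delta(y)\in(0,1]$ be the
degree and the different of the extension of completed residue fields. We use the
following facts from \cite{CTT}.

(a) The preimage of $[\zeta_s,\zeta_r]$ is a finite graph, on which $\delta$ is
continuous and piecewise monomial. At a point $y$ over the interior of the
interval, $n_y$ is the sum of the degrees of $\pi$ along the edges at $y$ that lie
over either one of the two directions \cite[\S\S3--4]{CTT}.

(b) For all but finitely many $\rho$, each $y$ over $\zeta_\rho$ lies on the
skeleton of an open annulus that is finite over an annulus
$\rho_1<|t|<\rho_2$. Choose a coordinate $x$ on it such that $|t|$ is proportional
to $|x|^{n_y}$. On the skeleton we have
\begin{equation} \label{Eq:delta}
\delta=\Big|\frac xt\cdot\frac{dt}{dx}\Big|
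\end{equation}
by \cite[Cor. 2.4.6]{CTT}, and near $y$ this is proportional to $|x|^{a_y}$ for an
integer $a_y$. We call such $\rho$ {\em ordinary}.

(c) Let $\rho\in|K^\times|$ be ordinary, and let $V$ be a connected component of
the preimage of $\{|t|<\rho\}$, of degree $n_V$ and genus $g_V\geq0$. The ends of
$V$ correspond to the points $y$ of its boundary $\partial V$. The genus formula
for wide open domains \cite[\S6]{CTT} reads
\begin{equation} \label{Eq:RH}
2g_V-2+2n_V=\sum_{q\in V(K)}\operatorname{ord}_q(dt)
+\sum_{y\in\partial V}(n_y-1-a_y).
\end{equation}
\end{Emp}

\begin{Emp}
{\bf Proof of Proposition \ref{P:disc} (a).}
Let $S'$ be the integral closure of $S_r$ in $E$, and let $\pi:Y\to\Delta(r)$ be the
corresponding finite map from a smooth connected affinoid curve. It has degree at
most $D$, and it is \'etale outside $\pi^{-1}(0)$. The inclusion $S'\subset K[[t]]$
defines a point $q_0\in\pi^{-1}(0)$ at which $t$ is a uniformizer, and this
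inclusion is the Taylor expansion at $q_0$.

Let $s<r$ be such that $E\not\subset M_s$. We must show that $s\geq|\ell_D|^Dr$.
Consider the function
\[
\Lambda(\rho):=\prod_{\pi(y)=\zeta_\rho}\delta(y)^{n_y},\qquad s<\rho<r.
\]
By \ref{E:diff} (a), it is continuous and piecewise monomial. At an ordinary
$\rho$, the dominant term in the Laurent expansion of $t$ in $x$ has degree $n_y$.
So \eqref{Eq:delta} gives $\delta(y)\geq|n_y|\geq|\ell_D|$. As $\sum n_y\leq D$, we
get
\begin{equation} \label{Eq:bounds}
|\ell_D|^D\leq\Lambda(\rho)\leq1.
\end{equation}

Let $\rho\in(s,r)\cap|K^\times|$ be ordinary. The derivative of $\log\Lambda$ with
respect to $\log\rho$ equals $\sum_ya_y$, the sum being over all $y$ above
$\zeta_\rho$. Let $V$ be as in \ref{E:diff} (c), and let $b_V$ be the number of its
points over $0$. The ramification indices at these points are at most $D$, hence
nonzero in $K$. So the first sum in \eqref{Eq:RH} equals $n_V-b_V$. Since
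$\sum_{y\in\partial V}n_y=n_V$, the formula becomes
\[
\sum_{y\in\partial V}a_y=2-2g_V-\#\partial V-b_V\leq1-b_V\leq0.
\]

Now let $V$ be the component containing $q_0$. If $n_V=1$, then $\pi$ has a section
through $q_0$ over $\{|t|<\rho\}$, and $S'\subset S_s$, contrary to the choice of
$s$. So $n_V\geq2$. As $\pi$ is unramified at $q_0$, this forces $b_V\geq2$.

We conclude that all slopes of $\log\Lambda$ on $(s,r)$ are at most $-1$. Thus
$\Lambda(\rho_2)/\Lambda(\rho_1)\leq\rho_1/\rho_2$ for $s<\rho_1<\rho_2<r$. By
\eqref{Eq:bounds}, $|\ell_D|^D\leq\rho_1/\rho_2$. Letting $\rho_1\to s$ and
$\rho_2\to r$ finishes the proof. \qed
\end{Emp}

\subsection{\'Etale towers}

Here we follow Dwork's principle of estimating the radius of convergence at a
generic point and transferring the estimate to the center.

\begin{Emp} \label{E:generic}
{\bf Sections at generic points.}
In the situation of Proposition \ref{P:disc} (b), rescale so that $r=1$, and put
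$\mu:=|\ell_D|$. The canonical reduction of $Y_i$ is a reduced curve, finite over
the affine line, and the formal fibers over its smooth points are open discs
\cite[Prop. 2.2]{BL}. So there is a set $\Omega\subset\Delta(1)(K)$, the complement
of finitely many residue classes, such that each residue class in $\Omega$ has as
its preimage in every $Y_i$ a disjoint union of open unit discs.

Let $q\in Y_n(K)$ lie over $\Omega$. Center the coordinates of the relevant discs at
$q$ and at its images. Each map of the tower then restricts to a finite \'etale
self-map $\phi=\sum_{j\geq1}c_jx^j$ of the open unit disc, of some degree $k\leq D$.
We have $|c_j|\leq1$ for all $j$, and $|c_k|=1$. Since $\phi'$ has no zero,
\[
|c_1|\geq|kc_k|\geq\mu.
\]
The inverse of $\phi$ at $0$ converges for $|x|<|c_1|^2$ and multiplies absolute
values by $|c_1|^{-1}\leq\mu^{-1}$. Composing the $n$ inverses, we see that the
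section of $Y_n\to Y_0$ through $q$ is defined on the open disc of radius
$\mu^{n+1}$ around the image of $q$.
\end{Emp}

\begin{Emp}
{\bf Proof of Proposition \ref{P:disc} (b).}
Let $u$ be an analytic function on $Y_n$, with supremum norm $\|u\|$. Since $Y_n$ is
\'etale over the disc, the divided derivatives $\partial^{[j]}u$ with respect to $t$
are analytic functions on $Y_n$. Their values at a point are the Taylor
coefficients of $u$ along the section through that point. By \ref{E:generic} and
the Cauchy inequality,
\[
|\partial^{[j]}u(q)|\leq\|u\|\,\mu^{-j(n+1)}
\]
for every $q$ over $\Omega$.

A nonzero function on $Y_n$ attains its supremum norm on the preimage of a nonempty
open subset of the canonical reduction, and so at some point over $\Omega$. The
inequality therefore holds at every point of $Y_n$, in particular at the points
over $0$. Hence the Taylor series of every $u$ at such a point belongs to $S_s$ for
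all $s<\mu^{n+1}$. The resulting homomorphism $\OO(Y_n)\to S_s$ is the required
section. \qed
\end{Emp}

\end{document}
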